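# Spectrum Slicing Is Optimal: Memory, Products and Factorizations in the Symmetric Eigenproblem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Filtered subspace iterations such as FEAST hold a fixed number of vectors. When more eigenpairs are wanted than fit in memory, the spectrum is cut into slices and each slice is paid for separately. This paper shows that in the worst case no algorithm avoids that price. With $S$ bits of memory, computing $k$ consecutive eigenpairs of a symmetric matrix of order $n$ to inverse-polynomial accuracy takes $n+kn^2/S$ matrix–vector products, up to logarithmic factors. The lower bound holds for all randomized adaptive algorithms, and a sliced form of FEAST attains it. For an eigenspace separated by a gap $\gamma$, the complexity is the smaller of this quantity and $k/\gamma$. We also treat shifted linear solves. With $n/p$ factorizations, a full diagonalization in a nearly linear number of solves needs about $p^2$ bits, which is the size of FEAST's reduced problem. The main tool is an exact representation of any adaptive sequence of products with a certain Wishart matrix by one matrix polynomial.

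**Key words.** symmetric eigenvalue problem, FEAST, spectrum slicing, matrix–vector complexity, time–space tradeoff

**AMS subject classifications.** 65F15, 65Y20, 68Q17

## 1. Introduction

Large eigenvalue problems are often limited by storage as much as by arithmetic. The Lanczos method can diagonalize a symmetric matrix of order $n$ with $n$ matrix–vector products, but it keeps a basis of $n$ vectors. Methods of fixed subspace dimension avoid this growth. FEAST [21] is a prominent example. Tang and Polizzi [25] showed that it is subspace iteration accelerated by an approximate spectral projector, and they discussed its use on several adjoining intervals. Such *spectrum slicing* is now the usual way to obtain more eigenvectors than can be stored [15, 22].

Slicing repeats work. Even for an evenly spread spectrum, a polynomial filter that isolates $s$ eigenvalues has degree about $n/s$ and is applied to $s$ vectors. Each slice then costs as many products as the whole Lanczos process. Convergence analyses do not say whether a different algorithm could do better in the same memory. There is some reason for hope: Kelner [16] recently showed that a sparse linear system can be solved in finite precision at essentially the cost of exact conjugate gradients.

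This paper answers the question for eigenvectors. Up to logarithmic factors, $k$ eigenpairs cost $n+kn^2/S$ products when $S$ bits are available. For a full diagonalization with $n\ln^2n\lesssim S\le n^2$, the number of products times the memory is therefore about $n^3$. In particular, with room for only a few vectors, nothing is substantially better than spending $n$ products on each eigenvector. We obtain the corresponding result in the presence of a spectral gap, and a tradeoff between memory, factorizations and solves for rational filters.

Lower bounds for randomized matrix–vector algorithms are known for extreme eigenvalues [5, 24], linear systems [10, 23] and low-rank approximation [26]. They allow unlimited memory, so none can exceed $n$ products. Those that reduce an adaptive algorithm to a Krylov method [7, 10, 23] also need $n$ to be a higher power of the number of products. Time–space tradeoffs for exact matrix problems are known when entries are read one at a time [1, 3]. They give nothing here, because one product involves all $n^2$ entries. Marsden, Sharan, Sidford and Valiant [18] related memory to the task of finding many null vectors, for an oracle that returns one row per query. To our knowledge, no polynomially superlinear lower bound was known on the number of products needed for eigenvectors.

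We use the method of Borodin and Cook [4]: divide the computation into short blocks and show that no block can produce many outputs. Since the memory at the start of a block may hold any function of the matrix, this requires probabilities as small as $2^{-S}$. The new ingredient is Theorem 3.4. It shows that Chebyshev's inequality for polynomials constrains every adaptive algorithm making up to $cn/\ln^3n$ products, and that each vector gained beyond that constraint has probability exponentially small in $n/\ln^2 n$.

## 2. Overview

Throughout, $A$ is real symmetric of order $n$, $\|A\|\le1$, and $n$ is large. We fix $a\ge3$ and put $\varepsilon=n^{-a}$. The constants $c,C>0$ may depend on fixed exponents such as $a$. Singular values are written $s_1\ge s_2\ge\cdots$, and $\operatorname{vol}(M)=\det(M^TM)^{1/2}$. A subspace is *$\epsilon$-close* to $\mathcal X$ if each of its unit vectors is within $\epsilon$ of $\mathcal X$. We study two problems, whose scalar inputs have $O(\ln n)$ bits.

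**Problem E (eigenpairs).** Given $\tau\in[-2,2]$ and $k\le n$, output the $k$ smallest eigenvalues above $\tau$, with orthonormal eigenvectors, of some symmetric $A'$ with $\|A'-A\|\le\varepsilon$. Each may be in error by $\varepsilon$. If there are fewer than $k$, output all of them. Full diagonalization is the case $\tau=-2$, $k=n$.

**Problem V (eigenspace).** An interval $\mathcal I$ contains at least $k$ eigenvalues, where $k\le n/2$. All other eigenvalues are at distance at least $\gamma\in[n^{-a},1/64]$ from $\mathcal I$. Output $k$ independent vectors whose span is $\varepsilon$-close to the invariant subspace of $\mathcal I$.

An *algorithm with $S$ bits* is in one of $2^S$ states before each query. The state and the step number determine the query. Together with the answer, they determine the next state and a list of complete vectors or eigenpairs, which is appended to a write-only output. Computation between queries is unrestricted, and a random string may be read at no charge. The algorithm makes at most $T$ queries and succeeds with probability at least $2/3$ on each input. There are three kinds of query.

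- A *real product* returns $Av$ for any $v\in\mathbb R^n$.
- A *binary product* returns $Av$ exactly for $v\in\{0,1\}^n$. Here the entries of $A$ are multiples of $2^{-b}$, with $12\log_2n\le b=O(\ln n)$. A product with a vector of $O(\ln n)$-bit entries costs $O(\ln n)$ binary products.
- A *shifted solve* returns $(zI-A-D)^{-1}v$ with error at most $\delta\|v\|$, where $\delta$ is a fixed negative power of $n$. The shift $z$ is complex, $v$ is real, and $D$ is real diagonal with $\|D\|\le\varepsilon$. The algorithm must tolerate any such error, and the answer is arbitrary if the matrix is singular. The number of *factorizations* is the number of distinct pairs $(z,D)$ used. The factors are not charged to memory.

The upper bounds come from the following algorithm.

> **Algorithm A** (Sliced FEAST with slice size $s$)
> 1. Draw a diagonal $D$ with independent entries uniform in $[-\varepsilon,\varepsilon]$. Set $A'=A+D$ and $\alpha\gets\tau$.
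> 2. By bisection, find the largest point $\beta\le2$ of a fine grid through $\tau$ such that $(\alpha,\beta)$ contains at most $s$ eigenvalues of $A'$, and no more than are still wanted. Call their number $e$.
> 3. Draw an $n\times e$ Gaussian matrix $Z$. With $P$ an approximate spectral projector of $A'$ for $(\alpha,\beta)$, form $\widehat A=Z^TA'PZ$ and $\widehat B=Z^TPZ$.
> 4. Solve $\widehat A\widehat X=\widehat B\widehat X\widehat\Lambda$ with $\widehat X^T\widehat B\widehat X=I$. Output the diagonal of $\widehat\Lambda$ with the columns of $PZ\widehat X$.
> 5. Set $\alpha\gets\beta$. Return to Step 2 unless $k$ pairs have been output or the grid is exhausted.

The analysis proceeds as follows.

- Section 3 constructs a random matrix with a large null space. It bounds the number of approximate null vectors that a short computation can find.
- Section 4 deduces the lower bounds for products. Up to logarithms, they are $n+kn^2/S$ for Problem E and $\min\{k/\gamma,\;n+kn^2/S\}$ for Problem V (Theorem 4.3).
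- Section 5 treats shifted solves. With $n/p$ factorizations and memory well below $p^2$, a diagonalization needs about $np^2/S$ solves (Theorem 5.1).
- Section 6 shows that both bounds for products are attained, and that the threshold $p^2$ is sharp (Theorem 6.2).

## 3. Adaptive Products and Matrix Polynomials

### 3.1. The hard matrix

Fix $g\in[1/n,1/2]$ and put
$$
K=2\lceil(300\ln n)^2\rceil,\qquad N=\Big\lfloor\frac n{16K}\Big\rfloor,\qquad Q=\Big\lfloor\frac N{2\ln N}\Big\rfloor,\qquad \Lambda=6\sqrt{n/N}.
$$
Thus $N\asymp n/\ln^2n$, $Q\asymp n/\ln^3n$ and $\Lambda\asymp\ln n$. The *levels* $\sigma_1,\dots,\sigma_K$ are the numbers $\pm g^{i/(K/2-1)}$ for $0\le i<K/2$. Every real $\sigma$ with $g\le|\sigma|\le1$ has a level $\sigma_\ell$ such that
$$
|\sigma-\sigma_\ell|\le\frac{|\sigma_\ell|}{4(\Lambda+1)}.\tag{3.1}
$$
Indeed, the next level away from zero is at relative distance at most $(\ln n)/(K/2-1)\le1/(200\sqrt{K/2})$, while $\Lambda+1\le36\sqrt{K/2}$ for large $n$.

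Let $m=KN\le n/16$, and let $G$ be an $m\times n$ standard Gaussian matrix. Define
$$
A=\frac1{4n}\,G^T\Sigma\,G,\qquad\Sigma=\operatorname{diag}(\sigma_1I_N,\dots,\sigma_KI_N).\tag{3.2}
$$
Call $G$ *regular* if its singular values lie in $[\frac12\sqrt n,\frac32\sqrt n]$. This fails with probability at most $2e^{-n/32}$ [9].

For regular $G$ we have $\|A\|\le9/16$, and $\ker A=\ker G$ has dimension at least $15n/16$. The nonzero eigenvalues of $A$ are those of $(GG^T)^{1/2}\Sigma(GG^T)^{1/2}/(4n)$. They therefore have modulus at least $g/16$.

### 3.2. A normal form for adaptive algorithms

A procedure with unlimited memory loses nothing by making its queries orthonormal. The conditioning argument in the next lemma is standard [5, 24]. What matters is the triangular identity it produces.

**Lemma 3.1.** *Let $U=[u_1,\dots,u_q]$ be orthonormal queries to the matrix (3.2), chosen adaptively, and let $V=GU$. On an enlarged probability space,*
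$$
V=\Xi+\Sigma VB,\tag{3.3}
$$
*where $\Xi$ is an $m\times q$ standard Gaussian matrix and $B$ is strictly upper triangular. If several independent copies of (3.2) are each queried $q$ times, in any adaptive order, their matrices $\Xi$ are independent.*

*Proof.* At query $j$, reveal both $v_j=Gu_j$ and $G^T\Sigma v_j$. These determine $Au_j$. Let $\Pi_j$ be the orthogonal projector onto the span of $\Sigma v_1,\dots,\Sigma v_j$, and let $U_j=[u_1,\dots,u_j]$.

Each revealed vector is the image of $G$ under a linear map determined by what was revealed earlier. After $j$ queries, the revealed data determine $GU_j$ and $\Pi_jG$. By induction, the remaining part $(I-\Pi_j)G(I-U_jU_j^T)$ is conditionally distributed as the same projection of a fresh standard Gaussian matrix.

Take an independent standard Gaussian vector $\eta_{j+1}$ and set
$$
\xi_{j+1}=(I-\Pi_j)v_{j+1}+\Pi_j\eta_{j+1}.
$$
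Since $u_{j+1}$ is a unit vector orthogonal to $U_j$, the vector $\xi_{j+1}$ is standard Gaussian conditionally on the whole past. That past may include everything revealed about other copies, which proves the claims about $\Xi=[\xi_1,\dots,\xi_q]$. Finally, $v_{j+1}-\xi_{j+1}$ lies in the range of $\Pi_j$, which is (3.3). ∎

Write $V_\ell$ and $\Xi_\ell$ for the $N$ rows belonging to level $\ell$. Then (3.3) becomes
$$
V_\ell=\Xi_\ell\,\Psi(\sigma_\ell),\qquad\Psi(\sigma)=(I-\sigma B)^{-1}.\tag{3.4}
$$
Because $B$ is nilpotent, $\Psi$ is a matrix polynomial. Every level thus sees the same polynomial through its own Gaussian matrix. We next measure how much a Gaussian matrix can hide. For an $N\times q$ matrix $Y$, put
$$
\mu(Y)=\sum_{i=1}^q\ln^+\frac{\sqrt N}{4s_i(Y)}.
$$

**Lemma 3.2.** *If $Y$ is standard Gaussian, $q\le N/(2\ln N)$ and $N$ is large, then $\mathbb E\,e^{N\mu(Y)/2}\le2$.*

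*Proof.* Let $\alpha=(N-q+1)/2$ and $x=N/16$. The unordered eigenvalues of $Y^TY$ have the density [20]
$$
\frac1{Z_{N,q}}\prod_i\lambda_i^{\alpha-1}e^{-\lambda_i/2}\prod_{i<j}|\lambda_i-\lambda_j|,\qquad
Z_{N,q}=2^{Nq/2}\prod_{j=1}^q\frac{\Gamma(1+\frac j2)\,\Gamma(\frac{N-q+j}2)}{\Gamma(\frac32)}.
$$
We must integrate $\prod_{\lambda_i<x}(x/\lambda_i)^{N/4}$. Consider the part of the integral where exactly $r\ge1$ eigenvalues are below $x$. Bound the difference of two small eigenvalues by $x$, and the difference of a small and a large one by the large one. The large eigenvalues then integrate to at most $Z_{N+r,q-r}$. Each small one contributes at most $x^\alpha/(\alpha-N/4)\le x^\alpha$. This part is therefore at most
$$
q^r\,x^{r(r-1)/2}\,x^{\alpha r}\,Z_{N+r,q-r}/Z_{N,q}.
$$
Using $\Gamma(1+j/2)\ge\Gamma(3/2)$ and $\Gamma(y+h)\le(y+h)^h\Gamma(y)$, we have
$$
\frac{Z_{N+r,q-r}}{Z_{N,q}}\le2^{-\alpha r}\prod_{i=1}^r\frac{\Gamma(\frac{N+i}2)}{\Gamma(\frac{N-q+r+i}2)\,\Gamma(\frac{N-q+i}2)}\le\Big(\frac{2^{-\alpha}N^{q/2}}{\Gamma(\alpha)}\Big)^r.
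$$
Since $\Gamma(\alpha)\ge(\alpha/e)^\alpha/\alpha$, the part is at most $\theta^r$, where $\theta=q\alpha N^q\,(eN/(32\alpha))^\alpha$. Now $\alpha\ge0.45N$ and $N^q\le e^{N/2}$, so $\theta\le N^2e^{N/2-0.72N}\le1/2$. Summing over $r\ge0$ gives the result. ∎

The degree of $\Psi$ can be far larger than $K$, so bounds at the levels would not ordinarily control it between them. They do here, because $\Psi$ is a resolvent with determinant one.

**Lemma 3.3.** *Let $B$ be strictly upper triangular and $\Psi(\sigma)=(I-\sigma B)^{-1}$. Suppose that $\sigma_0\ne0$ is real and*
$$
\sum_i\ln^+\big(s_i(\Psi(\sigma_0))/\Lambda\big)\le\mu.
$$
*If $\sigma$ is real and $|\sigma-\sigma_0|\le|\sigma_0|/(4(\Lambda+1))$, then for every $q\times t$ matrix $W$ with $t\le q$,*
$$
\operatorname{vol}(\Psi(\sigma)W)\le2^te^{3\mu}\operatorname{vol}(\Psi(\sigma_0)W).
$$

*Proof.* The matrix $X=\Psi(\sigma_0)-I=\sigma_0\Psi(\sigma_0)B$ is strictly upper triangular. With $\theta=(\sigma-\sigma_0)/\sigma_0$,
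$$
\Psi(\sigma)=(I-\theta X)^{-1}\Psi(\sigma_0).
$$
Truncate the singular values of $X$ at $\Lambda+1$. This gives $X=X_1+X_2$ with $\|X_1\|\le\Lambda+1$ and $s_i(X_2)\le(s_i(\Psi(\sigma_0))-\Lambda)_+$.

For complex $\theta$ with $|\theta|\le\theta_0=1/(2(\Lambda+1))$ we have $\|(I-\theta X_1)^{-1}\|\le2$, and
$$
I-\theta X=(I-\theta X_1)(I-Y(\theta)),\qquad Y(\theta)=\theta(I-\theta X_1)^{-1}X_2.
$$
Moreover,
$$
s_i(I-Y)\le1+s_i(X_2)/\Lambda\le\max\{1,\;s_i(\Psi(\sigma_0))/\Lambda\}.
$$
Hence the product of any set of singular values of $I-Y$ is at most $e^\mu$.

The holomorphic function $h(\theta)=\det(I-Y(\theta))$ has no zeros in the disc, since $\det(I-\theta X)=1$. Thus $\mu-\ln|h|$ is nonnegative and harmonic, with value $\mu$ at the origin. Harnack's inequality gives $|h|\ge e^{-2\mu}$ for $|\theta|\le\theta_0/2$.

The product of the $t$ largest singular values of $(I-Y)^{-1}$ equals the product of the $q-t$ largest singular values of $I-Y$, divided by $|h|$. It is therefore at most $e^{3\mu}$. The factor $(I-\theta X_1)^{-1}$ contributes at most $2^t$. ∎

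**Theorem 3.4.** *Let $A_1,\dots,A_J$ be independent copies of (3.2), built from $G_1,\dots,G_J$. Let a randomized procedure with unlimited memory make at most $q\le Q$ real products with each. There are random variables $\mu_j\ge0$ with*
$$
\mathbb E\exp\Big(\frac N2\sum_j\mu_j\Big)\le2^{JK}\tag{3.5}
$$
*for which the following holds almost surely. If $G_j$ is regular, and the span of the queries to $A_j$ contains a $t$-dimensional subspace that is $\epsilon$-close to $\ker G_j$, then*
$$
t\ln\frac1{2\Lambda\epsilon}\le2qg+4\mu_j.\tag{3.6}
$$

*Proof.* Add queries until there are exactly $q$ orthonormal ones for each copy. For one copy, drop the index $j$ and put $\mu=\sum_\ell\mu(\Xi_\ell)$. Lemmas 3.1 and 3.2 give (3.5).

Let $UW$ be an orthonormal basis of the subspace, so that $W^TW=I_t$. Regularity gives $\|V\|\le\frac32\sqrt n$ and $\|VW\|\le\frac32\sqrt n\,\epsilon$. Almost surely each $\Xi_\ell$ has full column rank, and then $\Psi(\sigma_\ell)=\Xi_\ell^+V_\ell$ by (3.4). Since $\frac32\sqrt n=\Lambda\sqrt N/4$, it follows that
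$$
\sum_i\ln^+\frac{s_i(\Psi(\sigma_\ell))}\Lambda\le\mu,\qquad\operatorname{vol}(\Psi(\sigma_\ell)W)\le(\Lambda\epsilon)^te^\mu.
$$
Now define
$$
\varphi(\sigma)=\det(W^T\Psi(\sigma)W).
$$
We have $|\varphi(\sigma)|\le\operatorname{vol}(\Psi(\sigma)W)$ for real $\sigma$. By (3.1) and Lemma 3.3,
$$
|\varphi(\sigma)|\le(2\Lambda\epsilon)^te^{4\mu}\qquad(g\le|\sigma|\le1).
$$

Complete $W$ to an orthogonal matrix $[W,W']$. Since $\det\Psi=1$, Jacobi's identity for complementary minors gives $\varphi(\sigma)=\det(W'^T(I-\sigma B)W')$. Thus $\varphi$ is a polynomial of degree at most $q$, and $\varphi(0)=1$.

The even part of $\varphi$ is a polynomial of degree at most $q/2$ in $\sigma^2$. Chebyshev's extremal inequality on $[g^2,1]$ yields
$$
1\le\Big(\frac{1+g}{1-g}\Big)^{q/2}(2\Lambda\epsilon)^te^{4\mu}\le e^{2qg}(2\Lambda\epsilon)^te^{4\mu}.
$$
Taking logarithms gives (3.6). ∎

The term $2qg$ in (3.6) is, up to a constant, what Chebyshev filtering delivers. The term $4\mu_j$ accounts for everything else. By (3.5), each unit of it costs about $N$ bits of luck or of stored information.

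## 4. Lower Bounds for Matrix–Vector Products

Exact products with a fixed-point matrix expose its low-order bits, and Section 6 will exploit them. We must therefore show that these bits do not circumvent Theorem 3.4. The next lemma adapts the lifting technique of Gribelyuk, Lin, Woodruff, Yu and Zhou [14] to adaptive products and to events of very small probability.

We use two facts about a lattice $\mathcal L$ of rank $r$, with dual $\mathcal L^*$ and successive minima $\lambda_i$.

- **(L1)** [2] We have $\lambda_1(\mathcal L^*)\lambda_r(\mathcal L)\le r$. The covering radius of $\mathcal L$ is at most $r/(2\lambda_1(\mathcal L^*))$.
- **(L2)** [19] Suppose $w\ge\lambda_r(\mathcal L)\sqrt{\ln(2r(1+1/\eta))/\pi}$. For every $x$ in the span of $\mathcal L$, the sum $\sum_{y\in\mathcal L}e^{-\pi\|y-x\|^2/w^2}$ is within a factor $1\pm\eta$ of $w^r/\det\mathcal L$.

**Lemma 4.1.** *Given a real symmetric $A$, let $\widetilde A=2^{-b}Z$. Here $Z$ is a symmetric integer matrix with independent upper-triangular entries, and $\mathbb P(Z_{ij}=z)$ is proportional to $\exp(-\pi(z-2^bA_{ij})^2/n^{10})$. Then $\|\widetilde A-A\|\le n^{-5}$ with probability $1-o(1)$.*

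*Every deterministic procedure making $r\le n/3$ binary products with $\widetilde A$ has a randomized simulation making at most $2r$ real products with $A$. For every $A$, the simulation produces each sequence of answers with at least half its true probability.*

*Proof.* The first claim follows from the Gaussian tail of the entries, which gives $\|Z-2^bA\|\le n^7$ with probability $1-o(1)$.

Call a rational subspace $E$ *good* if $E^\perp$ is spanned by integer vectors of length at most $n^2$. Let $d(E)\ge1$ be the determinant of the lattice $E\cap\mathbb Z^n$. Adjoining an integer vector $z\notin E$ multiplies $d(E)$ by at most $\operatorname{dist}(z,E)$.

The dual of $E^\perp\cap\mathbb Z^n$ is the projection of $\mathbb Z^n$ onto $E^\perp$. If $E$ is not good, (L1) therefore provides an integer $z$ with $0<\operatorname{dist}(z,E)<1/n$.

Maintain a subspace $E$, initially zero, as follows. Adjoin each binary query, then adjoin such vectors $z$ until $E$ is good, and reveal $Z|_E$. A query multiplies $d(E)$ by at most $\sqrt n$, and each extra vector divides it by at least $n$. Thus $\dim E\le3r/2$ throughout.

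A history $h$ of this process is the event that $Z|_E$ takes a given value. This event is a coset of the lattice $\mathcal L_E$ of symmetric integer matrices vanishing on $E$. Measure symmetric matrices by the Euclidean norm of their upper triangles. If the short vectors $z_i$ span $E^\perp$, then the matrices $z_iz_j^T+z_jz_i^T$ lie in $\mathcal L_E$, have norm at most $2n^4$, and span all symmetric matrices vanishing on $E$.

Apply (L2), with $w=n^5$ and $\eta=1/(20n)$, to $\mathcal L_E$ and to the lattice of all symmetric integer matrices. It shows that $\mathbb P(h\mid A)$ is within a factor $e^{\pm3\eta}$ of a quantity $f(h,A)$ that depends on $A$ only modulo the span of $\mathcal L_E$. That is, $f(h,A)$ depends only on $h$ and $A|_E$.

The current history $h$ determines the next subspace $E$. The simulation queries $A$ on that subspace and chooses an extension $h'$ of $h$ with probability proportional to $f(h',A)$. This probability is at least $e^{-6\eta}\,\mathbb P(h'\mid A)/\mathbb P(h\mid A)$. The product over all steps telescopes, and $e^{-6\eta r}\ge1/2$. ∎

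**Lemma 4.2.** *Let an algorithm with $S\ge n$ bits make $T$ real products with the matrix (3.2), or $T$ binary products with its rounding $\widetilde A$. Suppose that, with probability at least $1/2$, $G$ is regular and the output is $k$ independent vectors whose span is $(1/n)$-close to $\ker G$. Then*
$$
T\ge c\min\Big\{\frac{k\ln n}g,\ \frac{n+kn^2/S}{\ln^8n}\Big\}.
$$

*Proof.* Put $L=\ln(n/(2\Lambda))\ge\frac12\ln n$ and $r_0=\lfloor Q/3\rfloor$. Start the algorithm from a fixed state and step, and run it for $r\le r_0$ queries. For $t\le r_0$, consider the event that $G$ is regular and the first $t$ vectors output are independent and span a subspace $(1/n)$-close to $\ker G$.

Simulate the run by Lemma 4.1 if necessary, and append these $t$ outputs as queries. This makes at most $2r+t\le Q$ real products. By Theorem 3.4 and Markov's inequality, and since $2tg\le tL/2$, the event has probability at most
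$$
2^{K+1}\exp\big(-N(tL-8rg)/16\big).\tag{4.1}
$$

*Case $T\le r_0$.* Apply (4.1) to the whole run, with $t=\min\{k,r_0\}$. The probability is at least $1/2$, so $tL-8Tg\le1$ and $T\ge tL/(16g)$. The choice $t=r_0$ would give $T>r_0$. Hence $t=k$, and the lemma follows.

*Case $T>r_0$.* We may assume $T\le n^2$. Put
$$
t_*=\frac{8r_0g+32S/N}L,\qquad t=\lfloor t_*\rfloor+1.
$$
Suppose first that $t>r_0$. Then $S\ge cr_0N\ge cn^2/\ln^5n$. This gives $(n+kn^2/S)/\ln^8n\le Cn/\ln^3n\le CT$, as required.

Otherwise, divide the run into at most $2T/r_0$ blocks of at most $r_0$ queries. For a fixed block and a fixed initial state, (4.1) is at most $2^{K+1}e^{-2S}$. The sum over at most $n^2$ blocks and $2^S$ states is less than $1/2$. There is therefore a successful run in which every block outputs at most $t_*$ vectors. Consequently $k\le2Tt_*/r_0$, and
$$
T\ge\frac{kL}{32}\min\Big\{\frac1g,\ \frac{r_0N}{4S}\Big\}.
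$$
Since $r_0N\asymp n^2/\ln^5n$ and $T>r_0\asymp n/\ln^3n$, the lemma follows. ∎

**Theorem 4.3.** *Let $S\ge n$. Every algorithm with $S$ bits that uses real products, or binary products, satisfies*
$$
T\ge c\,\frac{n+kn^2/S}{\ln^8n}\quad\text{for Problem E},
$$
$$
T\ge c\min\Big\{\frac{k\ln n}\gamma,\ \frac{n+kn^2/S}{\ln^8n}\Big\}\quad\text{for Problem V}.
$$
*The first bound also holds, with $k=n$, for full diagonalization.*

*Proof.* The input is (3.2) or its rounding. With probability $1-o(1)$, $G$ is regular and the rounding error is at most $n^{-5}$. We use the Davis–Kahan $\sin\Theta$ theorem to compare invariant subspaces.

For Problem V, take $g=\max\{32\gamma,1/n\}$ and let $\mathcal I$ be centered at $0$ with half-width of order $n^{-4}$. Then $\mathcal I$ contains $n-m\ge k$ eigenvalues. All others are at distance at least $g/32\ge\gamma$ from it. Its invariant subspace is $32n^{-4}$-close to $\ker G$, so a correct output satisfies the hypothesis of Lemma 4.2. If $g=32\gamma$, the lemma gives the stated bound. If $g=1/n$, the first term in the lemma exceeds the second, and the bound again follows.

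For Problem E, take $g=1/n$ and $\tau\approx-1/(32n)$. For full diagonalization take $\tau=-2$. Modify the algorithm to discard each pair whose eigenvalue exceeds $1/(32n)$ in modulus. A correct run retains exactly $\min\{k,n-m\}\ge k/2$ vectors. They are within $\varepsilon$ of orthonormal vectors whose span is $Cn\varepsilon$-close to $\ker G$. Hence they are independent, and their own span is $Cn\varepsilon$-close to $\ker G$. Since $Cn\varepsilon\le1/n$, Lemma 4.2 applies, and its second term is again the smaller. ∎

## 5. Lower Bound for Shifted Solves

With one factorization per eigenvalue, inverse iteration needs very little memory. FEAST is designed for the opposite situation, in which each factorization serves many eigenvalues. The next theorem shows that this has an unavoidable cost.

**Theorem 5.1.** *Let $p=n/F$ and $n\le S\le p^2/\ln^6n$. An algorithm with $S$ bits that diagonalizes every $A$, using real products and shifted solves with at most $F$ factorizations, makes*
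$$
T\ge c\,\frac{np^2}{S\ln^6n}
$$
*queries. The shifts may be real or complex and may be chosen adaptively.*

*Proof.* The hypotheses give $p\ge\sqrt n$, and we may assume $T\le n^2$. Put
$$
J=2F,\qquad\nu=\lfloor n/J\rfloor,\qquad\rho=\frac1{12J},\qquad c_j=6j\rho.
$$
Let $A_1,\dots,A_J$ be independent copies of (3.2) of order $\nu$, with $g=1/\nu$. The parameters $K,N,Q,\Lambda$ now refer to order $\nu$, so that $N\asymp p/\ln^2n$ and $Q\asymp p/\ln^3n$. Let $A$ be the direct sum of the blocks $c_jI+\rho A_j$, padded with zeros to order $n$. All the $G_j$ are regular with probability $1-o(1)$.

Say that $z$ is *near* $j$ if $|z-c_j|<3\rho$. A shift is near at most one index. Define the solver block by block. If $z$ is not near $j$, it returns on block $j$ the first $d=\lceil\ln(12n/\delta)\rceil$ terms of
$$
\sum_{i\ge0}(z-c_j)^{-i-1}(\rho A_j+D_j)^iv_j,
$$
where $D_j$ and $v_j$ are the corresponding blocks of $D$ and $v$. Elsewhere it returns the exact solution, when there is one. For regular $G_j$ we have $\|\rho A_j+D_j\|\le\rho$, so this solver meets the error bound. A query whose shift is not near $j$ uses at most $d$ products with $A_j$.

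The eigenvalue $c_j$ of $A$ is separated from the others by at least $\rho/(16\nu)\ge1/(192n)$. Say that an output *belongs to $j$* if its eigenvalue is within $\rho/(32\nu)$ of $c_j$. As in Theorem 4.3, in a correct run the $j$th blocks of the vectors belonging to $j$ are independent, and their span is $(1/\nu)$-close to $\ker G_j$. There is also a set $\mathcal J$ of $F$ indices that no shift of the run is near. At least $15F\nu/16\ge n/4$ outputs belong to indices in $\mathcal J$.

Divide the run into stages of $r=\lfloor Q/(2d)\rfloor$ queries. Fix a stage, an initial state and a set $\mathcal J$, and condition on the $G_j$ with $j\notin\mathcal J$. Run the stage, stopping if a shift near $\mathcal J$ occurs. Let $t_j$ be the number of outputs belonging to $j\in\mathcal J$. Append the $j$th blocks of the first $t_j'=\min\{t_j,\lfloor Q/2\rfloor\}$ of them as queries to $A_j$.

This procedure makes at most $Q$ products with each $A_j$, $j\in\mathcal J$. We have $2Qg\le1$ and $\ln(\nu/(2\Lambda))\ge8$. If the outputs come from a correct run, (3.6) therefore gives $t_j'\le\mu_j$. By (3.5),
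$$
\mathbb P\Big(\sum_{j\in\mathcal J}\mu_j\ge u\Big)\le2^{FK}e^{-4S},\qquad u=\frac{8S}N.
$$
The sum over $n^2$ stages, $2^S$ states and $2^{2F}$ sets is $o(1)$. Also $u\le Cp/\ln^4n<\lfloor Q/2\rfloor$, so $t_j'<u$ forces $t_j=t_j'$.

Hence there is a correct run in which every stage has fewer than $u$ outputs belonging to $\mathcal J$. That run has at least $n/(4u)\ge2$ stages. Thus $T\ge rn/(8u)=rnN/(64S)$, and $r\asymp p/\ln^4n$ completes the proof. ∎

## 6. Slicing Attains the Bounds

In this section *accurately* means with error at most $n^{-C}$, and *with high probability* means except with probability $n^{-C}$. In both cases $C$ may be any prescribed constant. Numbers are rounded to $O(\ln n)$ bits unless stated otherwise.

With products alone, the difficulty is to solve $s$ ill-conditioned systems for the price of one. Following Kelner [16], we make the matrix congruent to the identity modulo a base $R$, so that Dixon's lifting [11] needs no modular inverse. Sharing the work among right-hand sides is an integer analogue of Coppersmith's block method [8].

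**Lemma 6.1.** *Let $R$ be a power of two with $n\le R\le n^{O(1)}$. Let $M\succeq I$ be a symmetric integer matrix with $M\equiv I\pmod R$ and $\|M\|\le H$, where $n\le H\le n^{O(1)}$. Let $C\ln n\le s\le n$.*

*Any $O(s)$ systems $Mx=f$, with integer right-hand sides of norm $n^{O(1)}$, can be solved accurately with high probability. This takes $O(ns\ln n)$ bits and $O(n)$ exact products of $M$ with vectors of $O(\ln n)$-bit entries.*

*Proof.* **Lifting.** Given an integer vector $r_0$, let $x_i\in\{0,\dots,R-1\}^n$ be congruent to $r_i$ modulo $R$, and put $r_{i+1}=(r_i-Mx_i)/R$. These vectors are integral. After $h$ products,
$$
r_0=Mx+R^hr_h,\qquad x=\sum_{i<h}R^ix_i.\tag{6.1}
$$
Thus the digits of $M^{-1}r_0$ modulo $R^h$ appear one at a time.

**Random auxiliary vectors.** The group $\mathcal G=\mathbb Z^n/M\mathbb Z^n$ has odd order at most $H^n$. Its characters, with values in $\mathbb R/\mathbb Z$, are the maps $u\mapsto u^TM^{-1}y$ for $y\in\mathcal G$. The character has the same order as $y$.

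Draw $U$ with $3s$ columns and $V$ with $s$ columns, with entries uniform in $\{0,\dots,w-1\}$. Every class of $\mathcal G$ has a representative of length at most $\sqrt nH$, and translating a column by it changes its distribution by at most $nH/w$ in total variation. For $w$ a large power of $n$, we may therefore treat the columns as independent uniform elements of $\mathcal G$.

Put $\theta=H^{-2n/s}/8$. Evaluate a character of order $d$ at a uniform element. The value is within $\theta$ of zero with probability at most $3\theta$ if $d\ge1/\theta$, and with probability $1/d$ otherwise. Fix a right-hand side $f$ and put $W=[f,V]$. With high probability, the following hold.

(a) No character of order at least $1/\theta$ is within $\theta$ of zero on all columns of $V$.

(b) No nonzero $y$ in the subgroup generated by the columns of $W$ has every entry of $U^TM^{-1}y$ within $\theta$ of an integer.

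Indeed, the large orders contribute at most $H^n(3\theta)^s\le H^{-n}$ to each failure probability. The subgroup in (b) has at most $d^{s+1}$ elements of order $d$, so its small orders contribute at most $\sum_{d\ge2}d^{\,s+1-3s}\le2^{-s}$.

**A nearby system with an integer solution.** Let $\mathcal L=\{z\in\mathbb Z^{s+1}:Wz\in M\mathbb Z^n\}$. Its dual consists of the real vectors congruent modulo one to the values of a character on the columns of $W$. A nonzero dual vector of length at most $\theta$ would come from a character of order at least $1/\theta$, contrary to (a). By (L1), the covering radius of $\mathcal L$ is at most $s/\theta$.

Choose $t=O(n/s)$ with $R^t\ge n^C\|W\|s/\theta$. The ball $\mathcal B$ of radius $s/\theta$ about $R^te_1$ contains a point of $\mathcal L$. For any $z\in\mathcal B$, the vector $y=M^{-1}Wz$ satisfies
$$
\|R^{-t}y-M^{-1}f\|\le n^{-C}.\tag{6.2}
$$
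Choose $h=O(n/s)$ so that $\|U^Ty\|_\infty\le\theta R^h/2$ for all $z\in\mathcal B$. By lifting the columns of $W$, accumulate
$$
\Phi=U^TM^{-1}W\bmod R^h.
$$
This matrix occupies $O(s^2h\ln R)=O(ns\ln n)$ bits.

We claim that an integer $z\in\mathcal B$ belongs to $\mathcal L$ if and only if every entry of $\Phi z/R^h$ is within $\theta/2$ of an integer. If $z\in\mathcal L$, then $y$ is integral and $\Phi z\equiv U^Ty\pmod{R^h}$, so the condition holds.

Conversely, assume the condition and apply (6.1) to $r_0=Wz$. Then $U^Tx\equiv\Phi z\pmod{R^h}$, and every entry of
$$
U^TM^{-1}r_h=R^{-h}U^Ty-R^{-h}U^Tx
$$
is within $\theta$ of an integer. Since $R$ is invertible modulo $|\mathcal G|$, the class of $r_h$ is a multiple of that of $r_0$. By (b) it is zero, and hence so is the class of $r_0$. This proves the claim.

A search through $\mathcal B$ therefore finds $z\in\mathcal L$ without further products. Lift $r_0=Wz$ for $t+O(1)$ steps, keeping only the digits within $O(1)$ positions of $t$. Since $y$ is integral and $\|R^{-t}y\|=n^{O(1)}$, these digits determine $R^{-t}y$ accurately. By (6.2), they determine $M^{-1}f$ accurately.

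The long residuals need not be stored. The vector $r_i-W\lfloor z/R^i\rfloor$ satisfies a recurrence that divides it by $R$ and adds a polynomially bounded term, so it stays polynomially bounded. The columns of $V$ cost $O(sh)=O(n)$ products once, and each right-hand side costs $O(n/s)$ more. ∎

**Theorem 6.2.**

1. *With $S\ge Cn\ln^2n$ bits, Problems E and V can be solved with $C(n+kn^2/S)\ln^5n$ binary products.*
2. *With $Cn\ln n$ bits, Problem V can be solved with $Ck\gamma^{-1}\ln n$ real products, or with $Ck\gamma^{-1}\ln^2n$ binary products.*
3. *Let $1\le p\le n$ be an integer and let $\delta$ be a sufficiently small power of $n$. A full diagonalization can be computed with $C(n+p^2)\ln n$ bits, $C(n/p)\ln^3n$ factorizations and $Cn\ln^3n$ queries.*

*Proof.* **Separation.** We use the Wegner and Minami estimates [6]. For any real symmetric $A$ and any interval of length $l$, the matrix $A'$ of Algorithm A has an eigenvalue in the interval with probability at most $Cnl/\varepsilon$. It has two with probability at most $C(nl/\varepsilon)^2$.

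Choose the grid spacing to be a small power of $n$. By union bounds, with high probability the eigenvalues of $A'$ are more than one spacing apart, and are at distance $n^{-O(1)}$ from all grid points. This remains true after sufficiently fine rounding of $D$. Every slice except the last then contains exactly $s$ eigenvalues.

**The filter.** For $x\ne0$,
$$
\operatorname{sign}x=\frac2\pi\int_{-\infty}^\infty\frac{xe^y}{x^2+e^{2y}}\,dy.
$$
The integrand is $\pm\frac12\operatorname{sech}(y-\ln|x|)$. By Poisson summation, the trapezoidal rule with step $1/(C\ln n)$, truncated to $|y|\le C\ln n$, is accurate for $n^{-O(1)}\le|x|\le5$. It has $O(\ln^2n)$ terms. The spectral projector for $(\alpha,\beta)$ is $\frac12[\operatorname{sign}(A'-\alpha I)-\operatorname{sign}(A'-\beta I)]$. It is therefore applied accurately through $O(\ln^2n)$ matrices of the form
$$
(A'-\alpha I)\big((A'-\alpha I)^2+\eta^2I\big)^{-1}=\operatorname{Re}\,(A'-(\alpha+i\eta)I)^{-1},
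$$
with $n^{-C}\le\eta\le n^C$, and their analogues for $\beta$.

Each of these takes one shifted solve per vector. With binary products, let all the data be multiples of $2^{-b'}$, and apply Lemma 6.1 to
$$
M=I+R\,4^{b'}\big((A'-\alpha I)^2+\eta^2I\big).
$$
For $R$ a large power of $n$, the matrix $R\,4^{b'}M^{-1}$ is an accurate approximation of the required inverse. Filtering $s+1$ vectors thus costs $O(n\ln^3n)$ binary products and $O(ns\ln n)$ bits.

**Counting and extraction.** Let $X$ be an orthonormal eigenbasis for $(\alpha,\beta)$, with $e$ columns, and let $Z$ be Gaussian. For the exact projector, $Z^TPZ=(X^TZ)^T(X^TZ)$, and $X^TZ$ is Gaussian. Its nonzero singular values lie between $n^{-O(1)}$ and $n^{O(1)}$ with high probability [12].

With $s+1$ columns in $Z$, the numerical rank of $Z^TPZ$ is therefore $\min\{e,s+1\}$. This is the test needed in Step 2, which uses $O(\ln n)$ such tests.

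With $e$ columns in $Z$, the exact reduced problem in Step 4 gives exactly the eigenpairs of the slice. The matrix $\widehat B$ is polynomially conditioned, and the eigenvalues are polynomially separated. Accurate data therefore give eigenpairs within $\varepsilon$. All slices refer to the same matrix $A'$, so the output solves Problem E.

**Costs.** There are at most $k/s+1$ slices, each with $O(\ln n)$ applications of the filter. Taking $s=\min\{n,\lfloor S/(Cn\ln n)\rfloor\}$ proves (1) for Problem E.

For Problem V, take $D=0$ and put the endpoints of the filter $\gamma/2$ outside $\mathcal I$. Filter $k$ Gaussian vectors, $s$ at a time. The exact projections form a matrix with smallest singular value at least $n^{-O(1)}$, so accurate filtering gives an $\varepsilon$-close span. This completes (1).

For (2), do the same one vector at a time, with a polynomial filter. The sign function has an accurate polynomial approximation of degree $O(\gamma^{-1}\ln n)$ on $[-5,-\gamma/2]\cup[\gamma/2,5]$ [13]. The Chebyshev recurrence evaluates it with a constant number of stored vectors, and amplifies rounding errors only polynomially.

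For (3), take $s=p$ and read the columns of $Z$ from the random string when they are needed. Form $\widehat A$, $\widehat B$ and $PZ\widehat X$ one column at a time. Only $D$, a constant number of vectors and the reduced matrices are stored. Each of the $O(n/p)$ slices uses $O(\ln^3n)$ factorizations and $O(p\ln^3n)$ queries. ∎

## 7. Conclusions

Theorems 4.3 and 6.2 determine, up to logarithmic factors, how many products the symmetric eigenproblem requires for every memory size from nearly linear upward. Two familiar strategies cover the whole range: polynomial filtering when the gap is large, and slicing otherwise. With real products, polynomial filtering is optimal up to a constant whenever $k\gamma^{-1}\ln n$ is the smaller term in Theorem 4.3. Theorems 5.1 and 6.2 show that a rational-filter method serving $p$ eigenvalues per factorization, with a nearly linear number of solves, needs about as much memory as a $p\times p$ reduced problem. The lower bounds apply also to complex Hermitian, generalized and non-Hermitian problems, which contain the real symmetric one.

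The results have limits. They are asymptotic worst-case statements with large constants, and they count queries rather than arithmetic. In particular, Lemma 6.1 contains a lattice search for which we claim no polynomial time bound. Its purpose is to show that Theorem 4.3 cannot be improved. The lower bounds use the fact that complete eigenvectors are output. They say nothing about eigenvalues alone, or about methods that exploit the entries of a sparse matrix.

Two questions seem the most natural next steps. One is whether the bound $np^2/S$ for shifted solves is attained when $S$ is much smaller than $p^2$. The other is whether the optimal number of products can be reached in polynomial time for every $S$. An answer to the second would bear on the loss of orthogonality between slices and the cost of restoring it, which remain practical concerns for FEAST [17, 25].
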